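\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Est}{Est}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Rej}{Rej}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{The Query Complexity of Almost Stable Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Flor\'een, Kaski, Polishchuk and Suomela showed that the size of a stable matching can be estimated within a factor $1\pm\epsilon$ by reading $\Delta^{O(\Delta/\epsilon)}$ preference lists, where $\Delta$ bounds the length of a list. We prove that the optimal number of queries is exponential in $\min\{\sqrt{\Delta/\epsilon},\,1/\epsilon\}$, up to factors polylogarithmic in $\Delta/\epsilon$ in the exponent. For constant $\Delta\ge3$, we also show that $\exp(\tilde\Theta(1/\sqrt\epsilon))$ queries are necessary and sufficient to find a participant's partner in an almost stable matching, although the relevant information can lie at distance $\Omega(1/\epsilon)$.

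The method is general: $d$ steps of any monotone, nonexpansive process with bounded fan-in can be simulated at almost every site with $\exp(\tilde O(\sqrt d))$ probes per site. We apply it also to many-to-many markets with substitutable, size-monotone choice functions.
\end{abstract}

\section{Introduction}

How much does one have to know about a large matching market in order to predict its outcome? Flor\'een et al.~\cite{fkps} proved that the answer does not depend on the size of the market, if the preference lists are short and a little instability is tolerated. They stop the Gale--Shapley algorithm~\cite{gs} after a number of rounds proportional to $1/\epsilon$. The partner of a participant can then be found by reading all lists within distance $O(1/\epsilon)$, and there may be exponentially many of these.

In this paper we determine how many lists have to be read. An exponential number is unavoidable, but the exponent is about $1/\sqrt\epsilon$.

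\subsection{Matchings}

An instance is a simple bipartite graph $\G=(R\cup B,E)$ with $n$ nodes, none of them isolated, in which every node ranks its incident edges in a strict order. The nodes of $R$ are \emph{red} and those of $B$ are \emph{blue}. All degrees are at most $\Delta$, where $\Delta\ge3$. Throughout, $0<\epsilon\le1/2$, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless we say that $\Delta$ is constant.

An edge outside a matching $M$ is \emph{unstable} if neither endpoint has an edge of $M$ that it ranks higher. A matching without unstable edges is \emph{stable}. All stable matchings of an instance have the same size, which we denote by $m$. The $2m$ matched nodes cover all edges, so
\begin{equation}\label{eq:sizes}
|E|\le2\Delta m,\qquad n\le4\Delta m.
\end{equation}

\begin{definition}
A matching $M$ is \emph{$\epsilon$-stable}~\cite{fkps} if it has at most $\epsilon|M|$ unstable edges. It is \emph{$\epsilon$-node-stable} if some set of at most $\epsilon|M|$ nodes covers all unstable edges.
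\end{definition}

An $\epsilon$-stable matching is $\epsilon$-node-stable, and an $(\epsilon/\Delta)$-node-stable matching is $\epsilon$-stable.

An instance is \emph{globally ranked} if all preferences are induced by one linear order on $E$. Its only stable matching is the greedy matching for that order.

\subsection{Model of Computation}

We use the \emph{preference oracle} of~\cite{fkps}. The nodes are named $1,\dots,n$, and a query to a node returns its colour and its ranked list of neighbours. An algorithm knows $n$, $\Delta$ and $\epsilon$. It may be randomised and adaptive, and we count only its queries.

A \emph{local computation algorithm} (LCA)~\cite{rtvx} is given a node and returns its partner, if any. Different calls share a random tape and nothing else. For each value of the tape, the answers must describe one matching. The cost of an LCA is the maximum number of queries in one call.

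\subsection{Statement of Results}

The estimator of~\cite{fkps} makes $\Delta^{O(\Delta/\epsilon)}$ queries. We replace the exponent by its square root, and by a still smaller quantity when $\Delta$ is large.

\begin{theorem}\label{thm:size}
There is a randomised algorithm that makes
\[
(\Delta/\epsilon)^{O\left(\min\left\{\sqrt{\Delta/\epsilon},\ \epsilon^{-1}\log\Delta\right\}\right)}
\]
queries and, with probability at least $2/3$, returns a number $\hat m$ such that $|\hat m-m|\le\epsilon m$.
\end{theorem}

There is a similar saving for the matching itself. Here the algorithm of~\cite{fkps} gives an LCA for $\epsilon$-stable matching of cost $\Delta^{O(\Delta^2/\epsilon)}$.

\begin{theorem}\label{thm:lca}
There is an LCA of cost $\exp\bigl(O(\sqrt{\Delta/\epsilon}\,\log^{3/2}(\Delta/\epsilon))\bigr)$ whose matching is $\epsilon$-node-stable with probability at least $2/3$. Consequently, cost $\exp\bigl(O(\Delta\epsilon^{-1/2}\log^{3/2}(\Delta/\epsilon))\bigr)$ suffices for an $\epsilon$-stable matching.
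\end{theorem}

The square root cannot be improved.

\begin{theorem}\label{thm:lower}
There are constants $c,\epsilon_0>0$ such that for all $\Delta\ge3$ and $\epsilon\le\epsilon_0$, each of the following tasks requires at least
\[
\exp\bigl(c\min\{\sqrt{\Delta/\epsilon},\ 1/\epsilon\}\bigr)
\]
queries for success probability $2/3$, even on globally ranked instances:
\begin{enumerate}
\item estimating $m$ with additive error $\epsilon n$;
\item computing an $\epsilon$-node-stable matching by an LCA.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:lca} is a consequence of a result about local processes in general. A \emph{system} consists of a finite set $V$ of \emph{cells}, a map $\Phi\colon\{0,1\}^V\to\{0,1\}^V$ and an initial state $z^0$. We write $z^{t+1}=\Phi(z^t)$. The system has \emph{fan-in} $k$ if each coordinate $\Phi_w$ depends on at most $k$ cells, the \emph{parents} of $w$. It is \emph{monotone} if $z\le z'$ implies $\Phi(z)\le\Phi(z')$, and \emph{nonexpansive} if $\|\Phi(z)-\Phi(z')\|_1\le\|z-z'\|_1$ for all $z,z'$. A \emph{probe} at $w$ returns $z^0_w$, the parents of $w$, and the function $\Phi_w$.

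\begin{theorem}\label{thm:sim}
Let $k,d\ge2$ and $0<\delta\le1/2$. There is a randomised algorithm that, given a cell $w$ of a monotone nonexpansive system with fan-in $k$, makes
\[
\exp\bigl(O(k\sqrt{d\log(1/\delta)}\,\log(kd))\bigr)
\]
probes and returns a bit $\hat z_w$, so that $\Ex\|\hat z-z^d\|_1\le\delta|V|$.
\end{theorem}

This also covers deferred acceptance in many-to-many markets~\cite{fleiner,hm}. In such a market a node $v$ chooses a subset $\Ch_v(A)$ from each set $A$ of incident edges, and rejects $\Rej_v(A)=A\setminus\Ch_v(A)$. We assume that $A\subseteq A'$ implies $\Rej_v(A)\subseteq\Rej_v(A')$ (\emph{substitutability}) and $|\Ch_v(A)|\le|\Ch_v(A')|$ (\emph{size monotonicity}). The oracle now returns $\Ch_v$ in place of the ranking. For $M\subseteq E$, let $M_v$ be the set of edges of $M$ at $v$. The set $M$ is \emph{feasible} if $\Ch_v(M_v)=M_v$ for all $v$. An edge $e\notin M$ is \emph{unstable} if $e\in\Ch_v(M_v\cup\{e\})$ for both endpoints $v$.

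\begin{theorem}\label{thm:many}
For these markets there is an LCA of cost $\exp\bigl(O(\Delta^2\epsilon^{-1/2}\log^{3/2}(\Delta/\epsilon))\bigr)$ that, given $v$, returns $M_v$ for a feasible set $M$. With probability at least $2/3$, this set has at most $\epsilon|E|$ unstable edges.
\end{theorem}

\subsection{Overview}

Section~\ref{sec:motivation} interprets the results and Section~\ref{sec:related} describes earlier work. Section~\ref{sec:algorithm} replaces the bits of a system by real numbers in $[-K,K]$ and smooths the update rule. Section~\ref{sec:analysis} shows that the smoothed system can be evaluated with $\exp(\tilde O(K))$ probes, and that the smoothing errors accumulate like a random walk, so that $K\approx\sqrt d$ is enough. Section~\ref{sec:applications} derives the four upper bounds. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Motivation and Implications}\label{sec:motivation}

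\subsection{Radius vs.\ Queries}

Let $\Delta$ be constant. A distributed algorithm for $\epsilon$-stable matching needs $\Theta(1/\epsilon)$ rounds~\cite{cc,fkps}. The standard way of obtaining a query algorithm, due to Parnas and Ron~\cite{pr}, reads the entire neighbourhood that a distributed algorithm would see. It therefore cannot do better than $\exp(\Omega(1/\epsilon))$. Theorem~\ref{thm:lca} shows that when this neighbourhood is large, a tiny, adaptively chosen part of it is enough.

Our bounds also locate the accuracy at which the problem stops being local. If $\epsilon=(\log n)^{-a}$ for a constant $a<2$, then $n^{o(1)}$ queries suffice, even if a ball of radius $1/\epsilon$ contains the whole market. The hard instances of Theorem~\ref{thm:lower} have $\exp(\Theta(1/\sqrt\epsilon))$ nodes, so $n^{\Omega(1)}$ queries are needed at $\epsilon=\Theta(\log^{-2}n)$.

\subsection{Given Order vs.\ Random Order}

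The size of the greedy matching for a \emph{random} edge order can be estimated with a number of queries polynomial in $\Delta/\epsilon$~\cite{yyi}. By Theorem~\ref{thm:lower} this fails for a given order, already when $\Delta=3$. Theorem~\ref{thm:size} gives a nearly matching upper bound. It applies to non-bipartite graphs too, because the greedy matching of the bipartite double cover consists of the two copies of each greedy edge.

\subsection{Upper vs.\ Lower Bounds}

For size estimation, the exponents in Theorems~\ref{thm:size} and~\ref{thm:lower} differ by a factor $O(\log(1/\epsilon))$ if $\Delta\le1/\epsilon$, and by $O(\log^2(\Delta/\epsilon))$ in general. Theorem~\ref{thm:lca} is tight up to logarithmic factors in the exponent for node-stability when $\Delta\le1/\epsilon$, and for $\epsilon$-stability when $\Delta$ is constant. We do not determine the dependence of LCAs on $\Delta$ outside these ranges.

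The factor $\sqrt d$ in Theorem~\ref{thm:sim} is necessary when $k=2$ and $\delta=1/d$. A bound of $\exp(o(\sqrt d))$, used in the proof of Theorem~\ref{thm:lca}, would contradict Theorem~\ref{thm:lower}.

\section{Related Work}\label{sec:related}

\subsection{Almost Stable Matching}

Ostrovsky and Rosenbaum~\cite{or} find a matching with at most $\epsilon|E|$ unstable edges in polylogarithmically many rounds for arbitrary degrees. Chang and Chatterjee~\cite{cc} reduce this to $O(\epsilon^{-4}\log\epsilon^{-1})$ rounds using shared randomness. Hassidim, Mansour and Vardi~\cite{hmv} give an LCA for markets with short random lists, which simulates the truncated Gale--Shapley algorithm on a whole neighbourhood. Gonczarowski et al.~\cite{gnor} prove quadratic query lower bounds for complete lists. We know of no earlier algorithm for our problems that is subexponential in $1/\epsilon$, and of no earlier superpolynomial lower bound for them.

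\subsection{Constant-Time Algorithms for Maximum Matching}

Constant-time estimation of matching size goes back to Parnas and Ron~\cite{pr}, Nguyen and Onak~\cite{no}, and Yoshida, Yamamoto and Ito~\cite{yyi}. Behnezhad, Roghani and Rubinstein~\cite{brr} prove that approximating a maximum matching within $\epsilon n$ takes $\Delta^{\Omega(1/\epsilon)}$ queries when $\log^4n\le\Delta\le n^\epsilon$. Cohen and Roghani~\cite{cr} obtain the matching exponent of $\Delta$ for bipartite graphs.

Like~\cite{brr}, we pass from a random instance to a guessing game on a tree with hidden labels. Their instance hides a few important edges at nodes of large degree. Ours works at degree three, and loses a little information in each of many layers. This is a form of broadcasting on trees~\cite{ekps}.

\subsection{Stable Matching and Nonexpansive Networks}

The description of stable matchings as fixed points of a network of comparators is due to Subramanian~\cite{sub}; see also Mayr and Subramanian~\cite{ms} and Feder~\cite{feder}, who study nonexpansive networks in general. The simulation of comparators by greedy matching comes from the same line of work~\cite{cfl,ms}. The fixed-point description for choice functions is that of Fleiner~\cite{fleiner} and Hatfield and Milgrom~\cite{hm}. We use these constructions and prove the properties that we need.

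The closest precedent for our algorithm is the interior-point method of Feder, Megiddo and Plotkin~\cite{fmp}, which finds a stable matching in parallel time $\tilde O(\sqrt{|E|})$. We also follow a path of continuous relaxations, and we also gain a square root. Their steps solve global linear systems, and Hassidim et al.~\cite{hmv} remark that their algorithm does not convert to an LCA. We solve our linear systems by the classical random-walk method~\cite{fl}. The use of analyticity in a strip is reminiscent of Barvinok's interpolation method~\cite{barvinok}.

\section{Algorithm}\label{sec:algorithm}

Fix a monotone system with fan-in $k\ge2$. A cell $w$ is \emph{constant} if $\Phi_w$ is a constant function, and \emph{active} otherwise.

\paragraph{The smoothed system.}
For an active cell $w$ and $u\in\mathbb R^V$, let
\[
F_w(u)=\max_A\min_{v\in A}u_v,
\]
where $A$ ranges over the sets of parents with $\Phi_w(1_A)=1$. These sets are nonempty. For $K>0$ and a state $z$, we have $F_w(K(2z-1))=K(2\Phi_w(z)-1)$.

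Let $\xi_v$, $v\in V$, be independent random variables with the symmetric density
\[
\kappa(y)=\frac1{\pi k\cosh(y/k)}.
\]
This is a scaled hyperbolic secant distribution, and
\begin{equation}\label{eq:mgf}
\Ex\,\ee^{\lambda\xi_v}=\frac1{\cos(\pi k\lambda/2)}\le\ee^{2k^2\lambda^2}\qquad\text{for }|k\lambda|\le1/2.
\end{equation}
Define
\[
G_w(u)=\Ex F_w(u+\xi),\qquad
\psi_\tau(x)=\artanh(\tanh\tau\tanh x)=\frac12\ln\frac{\cosh(x+\tau)}{\cosh(x-\tau)}.
\]
The odd function $\psi_\tau$ is a smooth truncation to $[-\tau,\tau]$. The \emph{smoothed system} with amplitude $\tau$ is given by $u^0_w(\tau)=(2z^0_w-1)\tau$ and
\begin{equation}\label{eq:rec}
u^{t+1}_w(\tau)=
\begin{cases}
\psi_\tau\bigl(G_w(u^t(\tau))\bigr)&\text{if $w$ is active,}\\
(2\Phi_w-1)\tau&\text{if $w$ is constant.}
\end{cases}
\end{equation}
A pair $(t,w)$ is a \emph{leaf} if $t=0$ or $w$ is constant. The value at a leaf is known after one probe.

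\paragraph{Evaluation.}
Let $d\ge2$ and $K\ge\ln d$ be integers. To estimate $u^t_w(K)$ for $t\le d$, we use recursion on the amplitude. Put
\[
p=\lceil\log_2(8d)\rceil,\qquad\alpha=2^{-9p},\qquad\tau_i=\frac i{128p},\qquad I=128pK,
\]
and $W=\lceil8\alpha^{-2}\ln(2(I+1)k^{d+1}\ee^d)\rceil$. For $0\le i\le I$, the estimate $\Est(i,t,w)$ of $u^t_w(\tau_i)$ is defined as follows. Each triple $(i,t,w)$ uses its own random numbers. It is evaluated only when needed, and at most once.

\begin{enumerate}
\item If $(t,w)$ is a leaf, return the exact value.
\item If $i<2p$, expand \eqref{eq:rec} through $2p$ levels, replace the non-leaf values at that depth by $0$, and return the result.
\item Otherwise, write $H_v=\psi_{\tau_i}\circ G_v$ and proceed as follows.
\begin{enumerate}
\item The \emph{prediction} at a pair $(t',v)$ is the polynomial extrapolation
\[
a^{t'}_v=\sum_{j=p}^{2p-1}c_j\Est(i-j,t',v),\qquad
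c_j=\prod_{\substack{p\le l<2p\\l\ne j}}\frac l{l-j}.
\]
\item Run $W$ independent random walks from $(t,w)$. At a non-leaf $(t',v)$, a walk adds $H_v(a^{t'-1})-a^{t'}_v$ to its score. It then moves to $(t'-1,v')$ with probability $\partial_{v'}H_v(a^{t'-1})$ for each parent $v'$, and stops with the remaining probability. It also stops at a leaf.
\item Return $a^t_w$ plus the average score.
\end{enumerate}
\end{enumerate}

The walks carry out one Newton step for the equations \eqref{eq:rec}, starting from the prediction.

\section{Analysis}\label{sec:analysis}

\subsection{Smoothness}

Let $S=\{x\in\mathbb C:|\im x|<\pi/4\}$.

\begin{lemma}\label{lem:step}
Let $w$ be active and let $H_w=\psi_\tau\circ G_w$.
\begin{enumerate}
\item[(a)] For $\tau\ge0$ and real $u,u'$, the partial derivatives of $H_w$ are nonnegative, their sum is at most $\tanh\tau$, and
\[
|H_w(u')-H_w(u)-\nabla H_w(u)\cdot(u'-u)|\le\|u'-u\|_\infty^2.
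\]
\item[(b)] The map $(\tau,u)\mapsto\psi_\tau(G_w(u))$ extends to a holomorphic map $S\times S^V\to S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $F_w$ is Lipschitz. Almost everywhere, one of its partial derivatives is $1$ and the others are $0$. With the product and the integral taken over the parents of $w$, we have
\begin{equation}\label{eq:grad}
\partial_vG_w(u)=\int\partial_vF_w(y)\prod_{v'}\kappa(y_{v'}-u_{v'})\,dy,\qquad\sum_v\partial_vG_w(u)=1.
\end{equation}
Since $|\kappa'|\le\kappa/k$, the absolute values of the second partial derivatives of $G_w$ sum to at most $1$. Moreover, $\psi_\tau'(x)=\frac12(\tanh(x+\tau)-\tanh(x-\tau))$ lies in $[0,\tanh\tau]$, and $|\psi_\tau''|\le1/2$. Thus the absolute values of the second partial derivatives of $H_w$ sum to at most $3/2$, and (a) follows.

For real $x$ and $|b|<\pi/2$, the number
\[
\cosh(x+\mathrm ib)=\cosh x\cos b+\mathrm i\sinh x\sin b
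\]
has modulus at least $\cosh x\cos b$, and its argument is at most $|b|$ in absolute value. The first fact shows that $G_w(u)=\int F_w(y)\prod_v\kappa(y_v-u_v)\,dy$ is holomorphic on $S^V$. By the identity theorem, \eqref{eq:grad} remains true there. By the second fact, each of the at most $k$ factors in the product has argument at most $\pi/(4k)$ in absolute value. Hence the numbers $\re\partial_vG_w(u)$ are nonnegative, and they sum to $1$.

Integrating along the segment from $\re u$ to $u$, we find that $\im G_w(u)$ is a convex combination of the numbers $\im u_v$. So $G_w$ maps $S^V$ into $S$. Finally, $\tanh$ maps $S$ conformally onto the unit disc, so $(\tau,x)\mapsto\psi_\tau(x)$ maps $S\times S$ holomorphically into $S$.
\end{proof}

The next bound does not depend on $t$.

\begin{lemma}\label{lem:deriv}
For $p\ge1$ and real $\tau$, the $p$th derivative of $u^t_w(\tau)$ is at most $2^pp!$ in absolute value.
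\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step}(b) and induction on $t$, the function $f=u^t_w$ maps $S$ holomorphically into $S$. For $r<\pi/4$,
\[
\frac{f^{(p)}(\tau)}{p!}\,r^p=\frac{\mathrm i}\pi\int_0^{2\pi}\im f(\tau+r\ee^{\mathrm i\theta})\,\ee^{-\mathrm ip\theta}\,d\theta.
\]
Letting $r\to\pi/4$ gives $|f^{(p)}(\tau)|/p!\le2(4/\pi)^{p-1}\le2^p$.
\end{proof}

\subsection{Accuracy and Cost of the Evaluation}

\begin{lemma}\label{lem:eval}
For every cell $w$ and every $t\le d$, computing $\Est(I,t,w)$ takes $(Kkd)^{O(K)}$ probes. With probability at least $1-\ee^{-d}$, the result is within $\alpha$ of $u^t_w(K)$.
\end{lemma}

\begin{proof}
The value at $(t,w)$ depends, through \eqref{eq:rec}, on at most $k^{d+1}$ pairs, and we consider only these. Call an index $i$ \emph{good} if the estimates with index $i$ have error at most $\alpha$ at all of these pairs.

If $i<2p$, then $\tau_i<1/64$. All values lie in $[-1,1]$, and by Lemma~\ref{lem:step}(a) each level of \eqref{eq:rec} divides the maximum error by at least $64$. Hence $i$ is good.

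Let $i\ge2p$. Condition on the random numbers of all smaller indices, and suppose that these indices are good. By Lemma~\ref{lem:deriv} and the remainder formula for Lagrange interpolation, extrapolation from exact values would have error at most
\[
2^p\prod_{j=p}^{2p-1}\frac j{128p}\le2^{-5p}.
\]
Also,
\[
\sum_j|c_j|\le\sum_{j=p}^{2p-1}\frac{(2p)^{p-1}}{(j-p)!\,(2p-1-j)!}=\frac{4^{p-1}p^p}{p!}\le2^{4p}.
\]
The prediction errors $\eta^{t'}_v=u^{t'}_v(\tau_i)-a^{t'}_v$ therefore satisfy $|\eta^{t'}_v|\le2^{-5p}+2^{4p}\alpha=2^{1-5p}$. They vanish at leaves, where the value is linear in $\tau$. At a non-leaf, Lemma~\ref{lem:step}(a) gives
\[
\Bigl|\eta^{t'}_v-\bigl(H_v(a^{t'-1})-a^{t'}_v\bigr)-\sum_{v'}\partial_{v'}H_v(a^{t'-1})\,\eta^{t'-1}_{v'}\Bigr|\le2^{2-10p}.
\]
By induction on $t'$, the expected score of a walk from $(t',v)$ is within $t'2^{2-10p}\le\alpha/2$ of $\eta^{t'}_v$.

Each term of a score is at most $2^{2-5p}$ in absolute value, so scores lie in $[-1,1]$. By Hoeffding's inequality, the average of $W$ scores differs from its expectation by more than $\alpha/2$ with probability at most $2\exp(-W\alpha^2/8)$. A union bound over the pairs and indices shows that all indices are good with probability at least $1-\ee^{-d}$.

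A call with index $i\ge2p$ makes $O(Wdkp)=(Kkd)^{O(1)}$ probes and recursive calls. These calls have index at most $i-p$, so the recursion has depth at most $I/p=128K$. A call with $i<2p$ makes at most $k^{2p+1}=k^{O(K)}$ probes.
\end{proof}

\subsection{Accumulation of Errors}

So far we have used only monotonicity. Nonexpansiveness ensures that the smoothed system stays close to the original one.

We first record the effect of truncation. For $K>0$ and real $x$, the inequality $\cosh(x+K)\ge\ee^{x+K}/2$ gives
\begin{equation}\label{eq:clip}
0\le K-\psi_K(x)\le\tfrac12\ln\bigl(1+\ee^{2(K-x)}\bigr)\le|K-x|+\tfrac12\ee^{-2|K-x|}.
\end{equation}
Squaring, and using that $\psi_K$ is odd, we get $(\psi_K(x)-\sigma K)^2\le(x-\sigma K)^2+1/2$ for $\sigma=\pm1$. The derivative of $y\mapsto\ln\cosh(\lambda\sqrt y)$ is at most $\lambda^2/2$, so
\begin{equation}\label{eq:clipcosh}
\cosh\bigl(\lambda(\psi_K(x)-\sigma K)\bigr)\le\ee^{\lambda^2/4}\cosh\bigl(\lambda(x-\sigma K)\bigr).
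\end{equation}

\begin{lemma}\label{lem:track}
Suppose that the system is also nonexpansive. Let $\sigma^t=2z^t-1$ and $0<k\lambda\le1/2$. Then
\[
P_t:=\sum_{w\in V}\cosh\bigl(\lambda(u^t_w(K)-K\sigma^t_w)\bigr)\le|V|\,\ee^{3k^2\lambda^2t}.
\]
\end{lemma}

\begin{proof}
Fix an order of the cells and switch them on one by one, starting from the all-zero state. For an active $w$, let $\iota(w)$ be the cell whose switch changes $\Phi_w$ to $1$. The map $\iota$ is injective, since $\Phi$ is nonexpansive. On the closed cone of vectors that are nonincreasing in this order, we have $F_w(u)=u_{\iota(w)}$.

Every line segment splits into finitely many pieces, each contained in such a cone. Hence $F(u)-F(u')=Q(u-u')$ for a nonnegative matrix $Q$, depending on $u$ and $u'$, with row sums $1$ and column sums at most $1$. For the nonnegative convex function $\varphi(x)=\cosh(\lambda x)-1$, Jensen's inequality gives
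\[
\sum_{w\text{ active}}\varphi\bigl(F_w(u)-F_w(u')\bigr)\le\sum_{v\in V}\varphi(u_v-u'_v).
\]
Take $u=u^t(K)+\xi$ and $u'=K\sigma^t$, and average over $\xi$. By Jensen's inequality, the symmetry of $\xi$, and \eqref{eq:mgf},
\[
\sum_{w\text{ active}}\varphi\bigl(G_w(u^t(K))-K\sigma^{t+1}_w\bigr)\le\ee^{2k^2\lambda^2}P_t-|V|.
\]
Constant cells have no error. Adding $|V|$ to both sides and applying \eqref{eq:clipcosh}, we obtain $P_{t+1}\le\ee^{2k^2\lambda^2+\lambda^2/4}P_t$. Since $P_0=|V|$, the lemma follows.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:sim}}

Let $L=\ln(4/\delta)$. If $L>d/4$, we compute $z^d_w$ directly with $k^{d+1}$ probes, which is within the claimed bound. Otherwise let $K=\lceil8k\sqrt{dL}\rceil$, and return $1$ exactly if $\Est(I,d,w)>0$.

Apply Lemma~\ref{lem:track} with $\lambda=\sqrt{L/d}/k$. The number of cells with $|u^d_w(K)-K\sigma^d_w|\ge K/2$ is at most $2|V|\ee^{3L-4L}=\delta|V|/2$. By Lemma~\ref{lem:eval}, the answer at any other cell is wrong with probability at most $\ee^{-d}\le\delta/2$. The same lemma bounds the number of probes, since $K\le5kd$. \qed

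\medskip

Say that a cell $w$ is \emph{violated} in a state $z$ if $\Phi_w(z)\ne z_w$. We use Theorem~\ref{thm:sim} in the following form.

\begin{lemma}\label{lem:fixed}
Let $\Phi$ be monotone and nonexpansive with fan-in $k$, and let $0<\gamma\le1/2$. There is a state $z$, determined by a random tape, in which the expected number of violated cells is at most $\gamma|V|$, and each bit of which can be computed with $\exp\bigl(O(k\gamma^{-1/2}\log^{3/2}(k/\gamma))\bigr)$ probes.
\end{lemma}

\begin{proof}
Start from $z^0=0$. By monotonicity the states $z^t$ increase, so the numbers $\|z^{t+1}-z^t\|_1$ sum to at most $|V|$. By nonexpansiveness these numbers do not increase. Thus $\|\Phi(z^d)-z^d\|_1\le|V|/d$; this is the truncation argument of~\cite{fkps}.

Apply Theorem~\ref{thm:sim} with $d=\lceil3/\gamma\rceil$ and $\delta=1/d$, using a fixed part of the tape for each cell. The resulting state $z$ satisfies $\|\Phi(z)-z\|_1\le|V|/d+2\|z-z^d\|_1$, and the expectation of this is at most $3|V|/d$.
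\end{proof}

\subsection{Proof of Theorem~\ref{thm:lca}}

The \emph{marriage system} has two cells $x_e,y_e$ for each edge $e$, and a \emph{terminal} cell $y_b$ for each blue node $b$. The cell $x_e$ belongs to the red endpoint of $e$ and records that it has proposed along $e$. The cell $y_e$ belongs to the blue endpoint and records that it has received a better proposal. The cell $y_b$ belongs to $b$. The update rules are as follows.
\begin{itemize}
\item If $e$ is first in the list of its red endpoint, then $x_e\gets1$. Otherwise $x_e\gets x_f\wedge y_f$, where $f$ is the preceding edge in that list.
\item If $e$ is first in the list of its blue endpoint, then $y_e\gets0$. Otherwise $y_e\gets x_f\vee y_f$, where $f$ is the preceding edge in that list.
\item If $f$ is last in the list of $b$, then $y_b\gets x_f\vee y_f$.
\end{itemize}
The system is monotone and has fan-in $2$. Flipping $x_f$ or $y_f$ changes exactly one of $x_f\wedge y_f$ and $x_f\vee y_f$, and each of these is used at most once. So the system is nonexpansive. A probe costs $O(1)$ queries, and $|V|\le3|E|\le6\Delta m$.

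In a state $z$, an edge $e$ is \emph{held} if $x_e=1$ and $y_e=0$. A node is \emph{faulty} if one of its cells is violated. Let $M(z)$ consist of the held edges with no faulty endpoint.

\begin{lemma}\label{lem:round}
If $z$ has $D$ violated cells, then $M(z)$ is a matching whose unstable edges are covered by at most $3D$ nodes. If $D=0$, then $y_b=1$ exactly for the blue nodes matched in the stable matching $M(z)$.
\end{lemma}

\begin{proof}
Suppose that $e$ and $f$ are held and that a red node ranks $e$ above $f$. The rules would force $x=0$ on all edges after $e$ in its list. So the node has a violated cell after $e$ and no later than $f$. The same holds at a blue node, where the rules would force $y=1$. Hence a node with $j$ violated cells has at most $j+1$ held edges. In particular, $M(z)$ is a matching, and at most $2D$ held edges have a faulty endpoint.

Let $U$ consist of the faulty nodes and their neighbours along held edges, so that $|U|\le3D$. An edge $e\notin M(z)$ with no endpoint in $U$ is not held, so $x_e=0$ or $y_e=1$. At a non-faulty red node, $x_e=0$ exactly if an earlier edge of its list is held. At a non-faulty blue node, $y_e=1$ exactly if an earlier edge of its list is held. This earlier edge belongs to $M(z)$ by the definition of $U$, so $e$ is not unstable. In the same way, a non-faulty blue node $b$ has $y_b=1$ exactly if it has a held edge.
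\end{proof}

\begin{lemma}\label{lem:size}
If a set $U$ of nodes covers the unstable edges of a matching $M$, then $\bigl||M|-m\bigr|\le|U|$.
\end{lemma}

\begin{proof}
Let $M^*$ be stable, and consider a path component of the symmetric difference of $M$ and $M^*$. Suppose that none of its edges is unstable for $M$. Then each of its edges has an endpoint that prefers an adjacent edge of the path. An interior node can play this role for only one edge, and there are fewer interior nodes than edges. This is a contradiction. So every path component meets $U$, and there are at most $|U|$ of them.
\end{proof}

Apply Lemma~\ref{lem:fixed} to the marriage system with $\gamma=\epsilon/(108\Delta)$, and let $M=M(z)$. The partner of a node is determined by $O(\Delta^2)$ bits of $z$, which gives the claimed cost. By Markov's inequality, $D\le18\gamma\Delta m$ with probability at least $2/3$. In that case at most $\epsilon m/2$ nodes cover the unstable edges. Lemma~\ref{lem:size} gives $|M|\ge m/2$, so $M$ is $\epsilon$-node-stable. For an $\epsilon$-stable matching, replace $\epsilon$ by $\epsilon/\Delta$. \qed

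\subsection{Proof of Theorem~\ref{thm:size}}

To estimate $m$, we need only the terminal cells to be correct, and this allows a smaller amplitude. Let $C$ be a large absolute constant, and put
\[
K=\Bigl\lceil C\min\bigl\{\sqrt{\Delta/\epsilon},\ \epsilon^{-1}\ln\Delta\bigr\}\Bigr\rceil,\qquad d=\lceil C\Delta/\epsilon\rceil.
\]
Then $K\ge(C/2)\ln(\Delta/\epsilon)\ge\ln d$. Start the marriage system from $z^0=0$ and write $u^t=u^t(K)$. Let $z^*$ be the fixed point to which the states $z^t$ increase, and let $\sigma=2z^*-1$.

\paragraph{The potential.}
Define
\[
\varphi(x)=
\begin{cases}
-x&\text{if }x\le-K/2,\\
(K/2-x)^2/(2K)&\text{if }|x|\le K/2,\\
0&\text{if }x\ge K/2.
\end{cases}
\]
This function is convex, nonincreasing and $1$-Lipschitz, and $\varphi(-x)=\varphi(x)+x$. Let $\Psi_t=\sum_w\varphi(\sigma_wu^t_w)$, and let $\Gamma_t$ be the contribution of the terminal cells to this sum. We have $\Psi_0\le K|V|$.

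Write $\bar x$ for the point of $[-3K/4,3K/4]$ nearest to $x$. By \eqref{eq:clip} and $\psi_K'\le1$, we have $x-\ee^{-K/2}\le\psi_K(x)\le x$ for $0\le x\le3K/4$. Since $\psi_K$ is odd and increasing, it follows that for all real $x$,
\begin{equation}\label{eq:drift}
\bigl|\overline{\psi_K(x)}-\bar x\bigr|\le\ee^{-K/2},\qquad\varphi(\psi_K(x))\le\varphi(x)+\ee^{-K/2}.
\end{equation}
For the second inequality, use the first when $x\ge0$, and use $\psi_K(x)\ge x$ when $x\le0$.

\paragraph{One step.}
Fix an edge $e$ and a time $t$. Let $x,y$ be the values of its two cells in $u^t$, and let $a=|x-y|$. The smoothed conjunction and disjunction, before truncation, are
\[
x'=\min\{x,y\}-\omega,\qquad y'=\max\{x,y\}+\omega,
\]
where $\omega=\Ex\max\{0,\xi_1-\xi_2-a\}$ for two independent noise variables $\xi_1,\xi_2$. We have $\max\{0,r\}\le4\ee^{r/4-1}$, and $\Ex\,\ee^{(\xi_1-\xi_2)/4}=2$ by \eqref{eq:mgf} with $k=2$. Hence $\omega\le3\ee^{-a/4}$. Put
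\[
J_{e,t}=\varphi(x')+\varphi(y')-\varphi(x)-\varphi(y).
\]
The derivative $\varphi'$ is $(1/K)$-Lipschitz, so
\begin{equation}\label{eq:J}
0\le J_{e,t}\le\omega\bigl(\varphi'(y')-\varphi'(x')\bigr)\le\omega(a+6)/K.
\end{equation}
Moreover, $J_{e,t}=0$ unless $[x',y']$ meets $[-K/2,K/2]$.

Let $\sigma_1,\sigma_2$ be the entries of $\sigma$ at the two cells of $e$. Then
\[
\varphi(\min\{\sigma_1,\sigma_2\}x')+\varphi(\max\{\sigma_1,\sigma_2\}y')\le\varphi(\sigma_1x)+\varphi(\sigma_2y)+J_{e,t}.
\]
This follows from $\varphi(-r)=\varphi(r)+r$, together with $x'+y'=x+y$ if the signs agree and $x'\le\min\{x,y\}$ if they differ.

Every active cell receives $\psi_K(x')$ or $\psi_K(y')$ from one edge, and each of these values is used at most once. Its entry in $\sigma$ is the corresponding minimum or maximum, because $z^*$ is a fixed point. Constant cells contribute nothing to $\Psi_{t+1}$, and terminal cells are not parents of any cell. Summing over the edges and using \eqref{eq:drift}, we get
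\[
\Psi_{t+1}\le\Psi_t-\Gamma_t+\sum_eJ_{e,t}+|V|\ee^{-K/2}.
\]
With $J=\sum_{t<d}\sum_eJ_{e,t}$, this gives
\begin{equation}\label{eq:flux}
\sum_{t<d}\Gamma_t\le K|V|+J+d|V|\ee^{-K/2}.
\end{equation}

\paragraph{Two bounds on $J$.}
By \eqref{eq:J}, each $J_{e,t}$ is $O(1/K)$. Hence $J=O(dm\Delta/K)$.

Now suppose that the minimum in the definition of $K$ is attained by the second term. We claim that $J=O(dm\log\Delta)$. Let $A=8\ln\Delta$, so that $A+6\le K/4$. A pair $(e,t)$ with $a>A$ has $J_{e,t}=O(1/\Delta)$, and these pairs contribute $O(dm)$ in total. If $a\le A$ and $J_{e,t}>0$, then $[x',y']\subseteq[-3K/4,3K/4]$. Since $x-x'=y'-y\ge\omega$, such a pair satisfies
\begin{equation}\label{eq:charge}
J_{e,t}\le\frac{A+6}K\,(\bar x-\overline{x'})=\frac{A+6}K\,(\overline{y'}-\bar y).
\end{equation}

Consider a red node with list $e_1,e_2,\dots$. Group the pairs $(e_j,t)$ with $t<d$ according to the value of $t-j$. There are at most $d+\Delta\le2d$ groups. Within a group, the value $x$ of one pair is $\psi_K(x')$ for the preceding pair. By \eqref{eq:drift}, the nonnegative numbers $\bar x-\overline{x'}$ in a group therefore sum to at most $3K/2+\Delta\ee^{-K/2}\le2K$. The same holds for $\overline{y'}-\bar y$ at a blue node.

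The $2m$ nodes of a stable matching cover all edges. So the pairs in \eqref{eq:charge} contribute at most $2m\cdot2d\cdot2(A+6)$, which proves the claim.

\paragraph{The estimator.}
Call a terminal cell $w$ \emph{bad} at time $t$ if $\sigma_wu^t_w\le K/4$. It then contributes at least $K/32$ to $\Gamma_t$. By \eqref{eq:flux}, the average number of bad terminal cells over $0\le t<d$ is at most
\[
32\Bigl(\frac{|V|}d+\frac J{dK}+|V|\ee^{-K/2}\Bigr)\le\frac{\epsilon m}4,
\]
provided that $C$ is large enough. Here we use the bound on $J$ that corresponds to the smaller term in the definition of $K$.

Pick a node and a time $t<d$ uniformly at random. Record $1$ if the node is blue and $\Est(I,t,w)>0$ for its terminal cell $w$, and record $0$ otherwise. By Lemmas~\ref{lem:eval} and~\ref{lem:round}, $n$ times the expected record is within $\epsilon m/4+n\ee^{-d}\le\epsilon m/2$ of $m$.

Return $n$ times the average of $O(\Delta^2/\epsilon^2)$ independent records. By \eqref{eq:sizes} and Chebyshev's inequality, the sampling error is at most $\epsilon m/2$ with probability at least $2/3$. By Lemma~\ref{lem:eval}, the number of queries is $(\Delta/\epsilon)^{O(K)}$. \qed

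\subsection{Proof of Theorem~\ref{thm:many}}

A state is now a pair of sets $X,Y\subseteq E$, of offered and rejected edges. The update rules at a red node $r$ and a blue node $b$ are
\[
X_r\gets E_r\setminus\Rej_r(E_r\setminus Y_r),\qquad Y_b\gets\Rej_b(X_b).
\]
This system has $2|E|$ cells and fan-in $\Delta$. It is monotone by substitutability. By size monotonicity, adding one edge to $A$ adds at most one edge to $\Rej_v(A)$, so it is nonexpansive.

Take the state given by Lemma~\ref{lem:fixed} with $\gamma=\epsilon/(6\Delta(\Delta+1))$. With probability at least $2/3$ it has $D\le6\gamma|E|$ violated cells. Call the edges of $X\setminus Y$ held, and call a node faulty if its rule is violated. Let $M$ consist of the held edges with no faulty endpoint. The set $M_v$ is determined by $O(\Delta^2)$ cells.

Put $A(r)=E_r\setminus Y_r$ and $A(b)=X_b$. The held edges at a non-faulty node $v$ are exactly $\Ch_v(A(v))$. By substitutability, $v$ rejects nothing from a subset of these, so $M$ is feasible.

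Let $U$ consist of the faulty nodes and their neighbours, and let $e=\{r,b\}\notin M$ have no endpoint in $U$. Then $e$ is not held. If $e\in Y$, then $e\in\Rej_b(A(b))$. Otherwise $e\notin X$, and $e\in\Rej_r(A(r))$. Let $v$ be the rejecting endpoint. We have $M_v=\Ch_v(A(v))$ and $M_v\cup\{e\}\subseteq A(v)$. So $\Ch_v(M_v\cup\{e\})$ contains $M_v$ and has at most $|M_v|$ elements, and $e$ is not unstable. The number of unstable edges is thus at most $\Delta|U|\le\Delta(\Delta+1)D\le\epsilon|E|$. \qed

\section{Lower Bound}\label{sec:lower}

We build a random comparator circuit in which the two inputs of a gate differ with probability about $1/s$. Such a gate shifts the probability of a $1$ by about $\pm1/s$, so these probabilities can stay away from $0$ and $1$ for about $s^2$ layers. Each layer also reduces correlations by a factor $1-\Theta(1/s)$. The correlation across the whole circuit is then $\exp(-\Omega(s))$.

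\subsection{Random Circuits}

Let $s\ge4$ be even. For integers $t\ge1$ and $h$, put
\[
g=\frac1{4s},\qquad T=\frac{s^2}2,\qquad p_h=\frac12+hg,\qquad a(t,h)=\max\{0,\,s^2-h^2-t\},
\]
and let $N=8s\lceil\ee^s\rceil$. Note that $1/4\le p_h\le3/4$ for $|h|\le s$.

The circuit is made of \emph{parts}, which are grouped into \emph{classes}. A part has input and output \emph{ports}, and each port has a bit. Each port lies in a \emph{pool} $(t,h,\text{red})$ or $(t,h,\text{blue})$, where $0\le t<T$ and $|h|\le s$. We call $t$ the \emph{layer} of the pool. There are four kinds of parts.

\begin{itemize}
\item \emph{Gates.} For $1\le t\le T$, the class $(t,h)$ consists of $Na(t,h)$ gates. Each has one input in $(t-1,h,\text{red})$ and one in $(t-1,h,\text{blue})$. The pairs of input bits $10,01,11,00$, with the red bit first, occur in the exact proportions
\begin{equation}\label{eq:law}
g,\quad g,\quad p_h-g,\quad1-p_h-g.
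\end{equation}
If $t<T$, a gate outputs the conjunction in $(t,h-1,\text{red})$ and the disjunction in $(t,h+1,\text{blue})$. The gates with $t=T$ are \emph{final} and have no outputs.

\item \emph{Sources.} Each of the two pools $(0,h,\cdot)$ has a class of $Na(1,h)$ sources. A source has one output, in that pool.

\item \emph{Turns.} Let $1\le t<T$. Since $a(t,h-1)+a(t,h+1)\ge2a(t+1,h)$, the two pools $(t,h,\cdot)$ together have at least as many gate outputs as gate inputs. One of them may be short of outputs, by at most $N(a(t+1,h)-a(t,h\pm1))\le2sN$. We make up the shortage with a class of turns. A turn has an output in this pool and an input, with the same bit, in the other pool.

\item \emph{Sinks.} Any remaining surplus of outputs in a pool is balanced by a class of sinks. A sink has one input, in that pool.
\end{itemize}

In each class of sources, turns or sinks, exactly a fraction $p_h$ of the parts have bit $1$. All class sizes are multiples of $N$, so these proportions and those in \eqref{eq:law} can be met. The construction has the following property:
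\begin{quote}
$(*)$ If a class has a port in a pool $(t,h,\cdot)$, then that port has bit $1$ in exactly a fraction $p_h$ of the class.
\end{quote}
We can therefore join the outputs of each pool to its inputs by a uniformly random bijection that preserves bits. The joined pairs are \emph{wires}. The circuit is acyclic, and its distribution is denoted by $\mathcal D_0$.

The distribution $\mathcal D_1$ is defined in the same way, except that for the final gates we replace $g$ by $1/8$ in \eqref{eq:law}, leaving $p_h$ unchanged. Property $(*)$ still holds.

\subsection{From Circuits to Matchings}

Let $3\le\Delta'\le s$. We process the parts in topological order and create nodes and edges. The edges are ranked globally in order of creation, and we maintain the greedy matching. At any moment, a red node \emph{shows} $1$ if it is unmatched, and a blue node shows $1$ if it is matched. Otherwise a node shows $0$. Every wire has a \emph{carrier}, a node of the colour of its pool that shows its bit.

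To \emph{copy} a carrier, join it to a new node of the opposite colour, which becomes the carrier. The new node shows the bit that the old one showed. The parts are translated as follows.
\begin{itemize}
\item A source becomes a path on three nodes, with the carrier at one end. The order of the two edges is chosen so that the carrier shows the required bit.
\item A gate becomes an edge between the carriers of its inputs. This edge joins the matching exactly if the input bits are $10$. Afterwards the red node shows the conjunction and the blue node shows the disjunction, and they carry the outputs. If the gate has class $(t,h)$ with $t<T$ and $t$ divisible by $\Delta'-2$, both carriers are then copied twice.
\item A turn becomes one copy. A sink creates nothing.
\end{itemize}
Finally, the nodes are named by a uniformly random permutation.

A carrier has an initial edge, at most $\Delta'-2$ gate edges, and possibly an edge by which it is copied. Hence all degrees are at most $\Delta'$. The index $h$ decreases along the gates of a red carrier and increases along those of a blue carrier, so there are no parallel edges.

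The sources create $O(Ns^3)$ nodes, the turns $O(Ns^4)$, and the double copies $O(Ns^5/\Delta')$. Thus $n=O(Ns^5/\Delta')$, and $n$ is the same for both distributions.

Whether an edge is matched depends only on the class and the bits of the part that created it. So the stable matching has a fixed size $m_i$ under $\mathcal D_i$. For an absolute constant $c_0>0$,
\begin{equation}\label{eq:gap}
m_1-m_0=\Bigl(\frac18-g\Bigr)N\sum_ha(T,h)=\Omega(Ns^3),\qquad\text{so}\qquad m_1-m_0\ge\frac{c_0\Delta'}{s^2}\,n.
\end{equation}

\subsection{Exploring the Circuit}

An \emph{explorer} makes steps of two kinds. It can draw a uniformly random part from a class of its choice, or follow a new wire from a port of a part it has seen. It learns the class of the part reached and the port of arrival. It learns a bit only if the part is a source. If a step reaches a part seen before, the explorer gives up.

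Unless it gives up, an explorer can simulate an oracle query with $O(s^2)$ steps. It assigns names to nodes at random as they are needed. For a query to an unused name, it draws a uniformly random node. This takes one step, because the nodes created by a part depend only on its class. To produce the list of a node, it follows the wires that the node carries. To identify each neighbour, it follows the wires of that neighbour back to the part that created it. The order of a list is the order along the wires, except at the middle node of a source, where it is determined by the bit of the source.

We compare the exploration with the following \emph{tree experiment}. A draw from a class is made as before. When a wire is followed, we choose uniformly among all ports on the opposite side of the pool that have the same bit. In both cases the part obtained is treated as a new copy, so the explorer never gives up and sees a forest.

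In the real circuit, the other end of a new wire is uniform among those ports that have the same bit and lie on no wire followed so far. The two experiments can thus be coupled to agree until a part is chosen for the second time. Every choice is among at least $N/4$ parts. Within $q$ steps, a repetition has probability at most $4q^2/N$.

Let $\mu_P$ be the distribution of the bits in the class of a part $P$. For a wire $f$ in a pool $(t,h,\cdot)$, let $\nu_f$ be the Bernoulli distribution with mean $p_h$. By $(*)$, the class and port reached by following a wire in the tree experiment are independent of all earlier bits. The bits of the new part $P$ have distribution $\mu_P$, conditioned on the bit of the wire.

Fix the coins of the explorer. It follows that the probability of a view is a factor that is the same for $\mathcal D_0$ and $\mathcal D_1$, multiplied by
\begin{equation}\label{eq:Z}
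Z=\sum_x\ \prod_P\mu_P(x_P)\Big/\prod_f\nu_f(x_f).
\end{equation}
Here $P$ ranges over the parts seen and $f$ over the wires followed. The sum is over the assignments $x$ of bits to ports that agree across these wires and with the observed source bits.

\subsection{Decay of Information}

Fix a view with $Z>0$. We allow each final gate in it to have either of its two distributions. Both have full support, so $Z>0$ for all such choices.

A \emph{branch} consists of a followed wire $f$ and all parts of its tree on one side of $f$. Restrict \eqref{eq:Z} to the parts and wires of the branch, and fix the bit of $f$ to be $x$. This gives a nonnegative function of $x\in\{0,1\}$ that is not identically zero. Scale it to have mean $1$ under $\nu_f$, and write the result as
\[
L(x)=1+\beta\chi(x),\qquad\chi(x)=\frac{x-p_h}{\sqrt{p_h(1-p_h)}}.
\]
We call $\beta$ the \emph{bias} of the branch. Since $|\chi|\le2$ and $\beta=\Ex[\chi L]$, we have $|\beta|\le2$. A port whose wire was not followed has an empty branch, with $L=1$ and $\beta=0$.

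The next bound holds for every view and all observed bits, so it is not affected by the adaptivity of the explorer.

\begin{lemma}\label{lem:decay}
A branch with $\ell$ parts, whose wire lies in layer $t$, has bias $|\beta|\le2\ell^7(1-g)^t$.
\end{lemma}

\begin{proof}
We use induction on $\ell$. The cases $\ell=0$ and $t=0$ are clear. Otherwise the first part $P$ of the branch is not a source. Number its entry port $0$. Its other ports $1,2,3$ lead to branches of sizes $\ell_1\ge\ell_2\ge\ell_3$, with functions $L_j$ and biases $\beta_j$. Missing ports count as empty branches. With expectations under $\mu_P$, and with $\chi_0$ the standardised bit at port $0$,
\[
\beta=\frac{\Ex[\chi_0L_1L_2L_3]}{\Ex[L_1L_2L_3]}.
\]
If $\ell_1=0$, then $\beta=0$. Otherwise let $\rho$ be the correlation between the bits at ports $0$ and $1$, so that $\Ex[\chi_0L_1]=\rho\beta_1$. Let $b=\max\{|\beta_2|,|\beta_3|\}$. We claim that
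\begin{equation}\label{eq:bias}
|\beta-\rho\beta_1|\le40b.
\end{equation}
This is trivial if $b>1/10$. Otherwise $|L_2L_3-1|\le4b+4b^2\le5b\le1/2$, and
\[
|\beta-\rho\beta_1|=\frac{\bigl|\Ex[L_1(\chi_0-\rho\beta_1)(L_2L_3-1)]\bigr|}{\Ex[L_1L_2L_3]}\le\frac{4\cdot5b}{1/2}.
\]

All ports of $P$ lie in layer $t-1$ or above. Port $1$ lies in layer $t-1$ only if $P$ is a non-final gate, port $0$ is an output and port $1$ is an input. In that case one of the two bits is always at most the other, and their means are $r$ and $r+g$ for some $r$. Then
\[
\rho^2=\frac r{r+g}\cdot\frac{1-r-g}{1-r}\le(1-g)^2.
\]
In every case, the induction hypothesis gives $|\rho\beta_1|\le2\ell_1^7(1-g)^t$. It also gives $b\le2\ell_2^7(1-g)^{t-1}\le4\ell_2^7(1-g)^t$. By \eqref{eq:bias},
\[
|\beta|\le2(\ell_1^7+80\ell_2^7)(1-g)^t.
\]
Since $\ell_1\ge\ell_2$, we have $\ell_1^7+127\ell_2^7\le(\ell_1+\ell_2)^7\le\ell^7$.
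\end{proof}

\begin{lemma}\label{lem:tv}
For an explorer that makes at most $q=\ee^{s/100}$ steps, the total variation distance between its views under $\mathcal D_0$ and $\mathcal D_1$ is $O(\ee^{-s/20})$, and so is the probability that it gives up.
\end{lemma}

\begin{proof}
Since $4q^2/N=O(\ee^{-s/20})$, it suffices to compare the two tree experiments. Fix a view, and change its final gates from one distribution to the other, one at a time.

Consider one final gate, with branches of biases $\beta_1,\beta_2$. Its distribution enters $Z$ only through the factor $\Ex[L_1L_2]=1+\rho\beta_1\beta_2$, where $\rho$ is the correlation between its inputs. Both inputs lie in layer $T-1$. By Lemma~\ref{lem:decay},
\[
|\beta_1\beta_2|\le4q^{14}(1-g)^{s^2-2}\le4q^{14}\ee^{-s/5}.
\]
The view has at most $q$ final gates. So the ratio of its two probabilities is $1\pm O(q^{15}\ee^{-s/5})=1\pm O(\ee^{-s/20})$.
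\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $s$ be the largest even integer not exceeding $c_1\min\{\sqrt{\Delta/\epsilon},1/\epsilon\}$, and let $\Delta'=\min\{\Delta,s\}$. If the constant $c_1>0$ is small enough, \eqref{eq:gap} gives $m_1-m_0>4\epsilon n$. Also $1/\epsilon=O(s^2)$, so we can make $s$ as large as we wish by the choice of $\epsilon_0$.

Suppose that one of the two tasks can be solved with $Q$ queries. In the second task, a successful LCA describes a matching $M$ with $\bigl||M|-m\bigr|\le\epsilon n$, by Lemma~\ref{lem:size}. Calling it on $O(\epsilon^{-2})$ random nodes estimates $|M|$ within $\epsilon n$ with probability $99/100$. For either task, we can therefore estimate $m$ within $2\epsilon n$, with probability at least $3/5$, using $O(s^4Q)$ queries. This distinguishes $\mathcal D_0$ from $\mathcal D_1$ with advantage at least $1/5$.

An explorer can simulate these queries with $O(s^6Q)$ steps. For large $s$, Lemma~\ref{lem:tv} now implies $Q=\Omega(s^{-6}\ee^{s/100})$, and hence $Q\ge\ee^{s/200}$. \qed

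\begin{thebibliography}{99}

\bibitem{barvinok} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{brr} S.~Behnezhad, M.~Roghani, and A.~Rubinstein. Local computation algorithms for maximum matching: new lower bounds. In \emph{Proc.\ FOCS}, 2023. arXiv:2311.09359.

\bibitem{cc} Y.-J.~Chang and K.~Chatterjee. A few shared random bits suffice for constant-round almost stable matching. arXiv:2608.24102, 2026.

\bibitem{cr} E.~Cohen and M.~Roghani. Optimal LCA and sublinear estimation for bipartite matching in $\Delta^{O(1/\varepsilon)}$ queries. arXiv:2611.06024, 2026.

\bibitem{cfl} S.~A.~Cook, Y.~Filmus, and D.~T.~M.~L\^e. The complexity of the comparator circuit value problem. \emph{ACM Transactions on Computation Theory}, 6(4), 2014.

\bibitem{ekps} W.~Evans, C.~Kenyon, Y.~Peres, and L.~J.~Schulman. Broadcasting on trees and the Ising model. \emph{Annals of Applied Probability}, 10(2), 2000.

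\bibitem{feder} T.~Feder. A new fixed point approach for stable networks and stable marriages. \emph{Journal of Computer and System Sciences}, 45(2), 1992.

\bibitem{fmp} T.~Feder, N.~Megiddo, and S.~A.~Plotkin. A sublinear parallel algorithm for stable matching. \emph{Theoretical Computer Science}, 233, 2000.

\bibitem{fleiner} T.~Fleiner. A fixed-point approach to stable matchings and some applications. \emph{Mathematics of Operations Research}, 28(1), 2003.

\bibitem{fkps} P.~Flor\'een, P.~Kaski, V.~Polishchuk, and J.~Suomela. Almost stable matchings in constant time. arXiv:0812.4893, 2008. Journal version: Almost stable matchings by truncating the Gale--Shapley algorithm, \emph{Algorithmica}, 58(1), 2010.

\bibitem{fl} G.~E.~Forsythe and R.~A.~Leibler. Matrix inversion by a Monte Carlo method. \emph{Mathematical Tables and Other Aids to Computation}, 4, 1950.

\bibitem{gs} D.~Gale and L.~S.~Shapley. College admissions and the stability of marriage. \emph{American Mathematical Monthly}, 69(1), 1962.

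\bibitem{gnor} Y.~A.~Gonczarowski, N.~Nisan, R.~Ostrovsky, and W.~Rosenbaum. A stable marriage requires communication. In \emph{Proc.\ SODA}, 2015. arXiv:1405.7709.

\bibitem{hmv} A.~Hassidim, Y.~Mansour, and S.~Vardi. Local computation mechanism design. \emph{ACM Transactions on Economics and Computation}, 4(4), 2016. arXiv:1311.3939.

\bibitem{hm} J.~W.~Hatfield and P.~R.~Milgrom. Matching with contracts. \emph{American Economic Review}, 95(4), 2005.

\bibitem{ms} E.~W.~Mayr and A.~Subramanian. The complexity of circuit value and network stability. \emph{Journal of Computer and System Sciences}, 44(2), 1992.

\bibitem{no} H.~N.~Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. In \emph{Proc.\ FOCS}, 2008.

\bibitem{or} R.~Ostrovsky and W.~Rosenbaum. Fast distributed almost stable matchings. In \emph{Proc.\ PODC}, 2015.

\bibitem{pr} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science}, 381, 2007.

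\bibitem{rtvx} R.~Rubinfeld, G.~Tamir, S.~Vardi, and N.~Xie. Fast local computation algorithms. In \emph{Proc.\ Innovations in Computer Science}, 2011.

\bibitem{sub} A.~Subramanian. A new approach to stable matching problems. \emph{SIAM Journal on Computing}, 23(4), 1994.

\bibitem{yyi} Y.~Yoshida, M.~Yamamoto, and H.~Ito. An improved constant-time approximation algorithm for maximum matchings. In \emph{Proc.\ STOC}, 2009.

\end{thebibliography}

\end{document}
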